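\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{THEOREM}
\newtheorem{lem}{LEMMA}[section]
\theoremstyle{definition}
\newtheorem{rem}{REMARK}
\newcommand{\infspec}{\operatorname{inf\,spec}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\Hh}{{\mathcal H}}
\newcommand{\Q}{{\mathcal Q}}
\newcommand{\X}{{\mathcal X}}
\newcommand{\Dom}{{\mathcal D}}
\newcommand{\Hf}{H_{\mathrm f}}
\newcommand{\Pf}{P_{\mathrm f}}
\newcommand{\jf}{j_{\mathrm f}}
\newcommand{\lc}{\lambda_{\mathrm c}}
\newcommand{\meff}{m_{\mathrm{eff}}}
\newcommand{\ba}{{\mathbf a}}
\newcommand{\bw}{{\mathbf w}}
\newcommand{\bC}{{\mathbf C}}
\newcommand{\bl}{{\boldsymbol\lambda}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\Rea}{\operatorname{Re}}
\numberwithin{equation}{section}

\begin{document}

\title[The binding threshold in non-relativistic QED]
{Critical behaviour and zero-range limit at the binding threshold in non-relativistic QED}
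\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine how the ground state of a spinless particle coupled to the quantized radiation field emerges when a short-range potential $\lambda V$ is deepened. The fine structure constant and the ultraviolet cutoff are arbitrary, and we use neither an infrared cutoff nor the dipole approximation. A ground state exists if and only if $\lambda$ exceeds a critical value $\lc$. At $\lc$ there is exactly one zero-energy resonance, and the binding energy vanishes like $(\lambda-\lc)^2$, with a coefficient that we identify. Near $\lc$ the rescaled Hamiltonian converges to a point interaction for a particle with the renormalized mass $\meff$. In particular, two compactly supported critical wells at a large distance $R$ bind with energy $0.3216\ldots/(2\meff R^2)$.
\end{abstract}

\maketitle

\section{INTRODUCTION AND MAIN RESULTS}

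\noindent The potentials in this paper are attractive and of short range. We assume that (i)~$V\le0$ is not almost everywhere zero, and (ii)~$V$ belongs to $L^1(\R^3)\cap L^\infty(\R^3)$ and tends to zero at infinity. No smoothness or symmetry is required. We write $W=-V$ and $w=W^{1/2}$.

For the Schr\"odinger operator $p^2+\lambda V$ the birth of the ground state is well understood. There is no bound state up to and including a threshold $\lambda_0>0$. At $\lambda_0$ there is a zero-energy resonance, and beyond it the eigenvalue starts like $-(\lambda-\lambda_0)^2$, as shown by Klaus and Simon \cite{KS80}. Near the threshold the shape of $V$ is forgotten: on large scales the potential acts as a point interaction, which is characterized by its scattering length \cite{BP,AGHH}.

\vskip6pt We ask the same questions for the Pauli--Fierz operator
\begin{equation}\label{eq:H}
H_\lambda=\Pi^2+\Hf+\lambda V,\qquad \Pi=p+\sqrt\alpha\,A(x),\qquad\lambda\ge0,
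\end{equation}
on $\Hh=L^2(\R^3)\otimes\F$, where $\F$ is the photon Fock space. The self-energy, the binding energy and the threshold are
\[
E_0=\infspec H_0,\qquad e(\lambda)=E_0-\infspec H_\lambda,\qquad \lc=\sup\{\lambda:\ e(\lambda)=0\}.
\]
Griesemer, Lieb and Loss \cite{GLL} proved that $\lc\le\lambda_0$ and that a ground state exists when $e(\lambda)>0$. The field lowers the threshold. This enhanced binding was found by Hiroshima and Spohn \cite{HS01} in the dipole approximation. For the full model at small $\alpha$ it is due to Hainzl, Vougalter and Vugalter \cite{HVV}, and with spin to \cite{CH,CVV}. Catto, Exner and Hainzl \cite{CEH}, whose paper is our starting point, used the Klaus--Simon law for an auxiliary Schr\"odinger operator to obtain a shift of order $\alpha$. Further estimates for small $\alpha$ are in \cite{BV,BLV}. K\"onenberg and Matte \cite{KM} proved enhanced binding without any smallness assumption. A regime without ground state was established in the dipole approximation by Hiroshima, Spohn and Suzuki \cite{HSS}. For scalar fields see \cite{Sp,BSS}.

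These results estimate the position of the threshold. To our knowledge they leave open, for every $\alpha>0$ however small, what happens there: whether $H_{\lc}$ has a ground state, with which exponent $e(\lambda)$ vanishes, and what the weakly bound state looks like.

\vskip6pt We answer these questions for all $\alpha$ and all cutoffs. The difficulty is that photons are massless. There is no spectral gap that would allow a reduction to a one-particle problem, and the Birman--Schwinger operator is not compact. Moreover, the radius of the ground state diverges at the threshold, and the usual infrared bounds diverge with it. We replace them by a bound on the photon number which is local in the position of the particle and uniform up to the threshold.

\vskip6pt We take $\hbar=c=1$ and bare mass $\frac12$, and fix $\alpha\ge0$ and $\Lambda>0$. The vector potential is
\[
A(x)=\sum_{\sigma=1,2}\int_{|k|\le\Lambda}\frac{\varepsilon_\sigma(k)}{2\pi|k|^{1/2}}\big[a_\sigma(k)e^{ik\cdot x}+a^*_\sigma(k)e^{-ik\cdot x}\big]\,dk ,
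\]
with real orthonormal polarization vectors $\varepsilon_\sigma(k)\perp k$. The field energy and momentum are $\Hf=d\Gamma(\omega)$, where $\omega(k)=|k|$, and $\Pf=d\Gamma(k)$. Put
\[
U=e^{i\Pf\cdot x},\qquad K=U(H_0-E_0)U^* .
\]
After Fourier transformation in $x$, the operator $K$ acts as multiplication by
\begin{equation}\label{eq:fiber}
K(P)=(P-v)^2+\Hf-E_0=K(0)-2P\cdot v+|P|^2,\qquad v=\Pf-\sqrt\alpha\,A(0).
\end{equation}

We regard one-photon vectors as transverse vector fields $h(k)$ and call $h$ \emph{real} if $h(k)=-\overline{h(-k)}$. The operators $\varphi(h)=a(h)+a^*(h)$ with real $h$ are the smeared electric fields. They commute, and they identify $\F$ with the $L^2$ space of a Gaussian measure. Positivity and absolute values always refer to this \emph{electric representation}, which is the usual one rotated by $e^{i\pi N/2}$, where $N$ is the photon number. The operator $U$ preserves positivity, because $e^{ik\cdot x}$ preserves reality. We use three known facts, valid for all $\alpha$ and $\Lambda$.

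\begin{itemize}
\item[(F1)] $H_0$ is self-adjoint on $\Dom(p^2)\cap\Dom(\Hf)$ \cite{Hi02,HH}, and $K(P)$ is self-adjoint on $\Dom(\Pf^2)\cap\Dom(\Hf)$ \cite{LMS,Hi07}.
\item[(F2)] Zero is a simple eigenvalue of $K(0)$, with a strictly positive normalized eigenvector $\Phi$. The existence of a ground state is due to Hasler and Siebert \cite{HaS}. The inequality $\infspec K(P)\ge\infspec K(0)$, and the fact that $e^{-K(0)}$ improves positivity, are in \cite{Hi07}.
\item[(F3)] If adding a potential that satisfies (i) and (ii) lowers the bottom of the spectrum of $H_0$, then the new bottom is an eigenvalue \cite[Theorem 2.1]{GLL}.
\end{itemize}

The vector $\Phi$ describes the dressed particle at rest. Its renormalized mass is given by the usual formula of second order perturbation theory in $P$ (cf.~\cite{HS05}),
\begin{equation}\label{eq:D}
D=\frac1{2\meff}=1-\frac43\sum_{i=1}^3\|K(0)^{-1/2}v_i\Phi\|^2 .
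\end{equation}
We shall see that this is well defined and that $0<D\le1$.

Let $\X$ be the space of functions $u:\R^3\to\F$ whose Fourier transform is a function with $\int\|K(P)^{1/2}\hat u(P)\|^2dP<\infty$. Lemma~\ref{lem:current} will show that $\X\subset L^\infty+L^2$. By a solution of $Ku=\lambda Wu$ we mean a $u\in\X$ with $K(P)\hat u(P)=\lambda\,\widehat{Wu}(P)$ for almost every $P$.

\begin{thm}\label{thm:1}
Assume {\rm(i)} and {\rm(ii)}. Then $0<\lc<\infty$, and the following holds.

{\rm(a)} $H_\lambda$ has a ground state if and only if $\lambda>\lc$.

{\rm(b)} The solutions of $Ku=\lc Wu$ form a one-dimensional space. It is spanned by a function $u$ that behaves like $\Phi/|x|$ at infinity, in the sense that
\[
t^{-1}u(x/t)\longrightarrow\Phi/|x|\quad\text{in }L^2_{\rm loc}(\R^3;\F)\text{ as }t\downarrow0 .
\]

{\rm(c)} Define
\begin{equation}\label{eq:ell}
\frac1{\ell(\lambda)}=\frac{\meff}{2\pi}\,(\lambda-\lc)\int_{\R^3}|V(x)|\,\|u(x)\|^2\,dx .
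\end{equation}
As $\lambda\downarrow\lc$, the binding energy and the normalized nonnegative ground state $\Psi_\lambda$ satisfy
\begin{equation}\label{eq:law}
e(\lambda)=\frac{1+o(1)}{2\meff\,\ell(\lambda)^2},\qquad
\bigg\|U\Psi_\lambda-\frac{e^{-|x|/\ell(\lambda)}}{\sqrt{2\pi\ell(\lambda)}\;|x|}\otimes\Phi\bigg\|\longrightarrow0 .
\end{equation}
\end{thm}

The second theorem shows that $\ell(\lambda)$ is the scattering length of the dressed particle, on both sides of the threshold. Fix distinct points $y_1,\dots,y_n\in\R^3$ and real numbers $\beta_1,\dots,\beta_n$. For $z>0$ put
\[
G_z(x)=\frac{e^{-\sqrt{z/D}\,|x|}}{4\pi D|x|},\qquad
\Gamma_{ii}(z)=\frac{\sqrt{z/D}-\beta_i}{4\pi D},\qquad \Gamma_{ij}(z)=-G_z(y_i-y_j)\quad(i\ne j).
\]
Let $h$ be the Hamiltonian of a particle of mass $\meff$ with point interactions of inverse scattering lengths $\beta_i$ at the points $y_i$. It is the self-adjoint operator on $L^2(\R^3)$ such that, for large $z$,
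\begin{equation}\label{eq:krein}
(h+z)^{-1}=(Dp^2+z)^{-1}+\sum_{i,j}[\Gamma(z)^{-1}]_{ij}\,|G_z(\cdot-y_i)\rangle\langle G_z(\cdot-y_j)| .
\end{equation}
Its spectrum consists of $[0,\infty)$ and the eigenvalues $-z<0$ with $\det\Gamma(z)=0$; see \cite[Section II.1]{AGHH}. Let $(S_tf)(x)=t^{-3/2}f(x/t)$.

\begin{thm}\label{thm:2}
Assume {\rm(i)} and {\rm(ii)}, and if $n\ge2$ assume that $V$ has compact support. Let $\lambda_i(t)$ satisfy $1/\big(t\,\ell(\lambda_i(t))\big)\to\beta_i$ as $t\downarrow0$, and put
\[
h_t=t^{-2}\,S_tU\Big(H_0+\sum_{i=1}^n\lambda_i(t)\,V(x-y_i/t)-E_0\Big)U^*S_t^* .
\]
Then, as $t\downarrow0$,

{\rm(a)} $F(h_t)\to F(h)\otimes|\Phi\rangle\langle\Phi|$ strongly, for every continuous $F$ vanishing at infinity;

{\rm(b)} $e^{-i\tau h_t}(\phi\otimes\Phi)\to(e^{-i\tau h}\phi)\otimes\Phi$ for every $\phi\in L^2(\R^3)$, uniformly for bounded~$\tau$;

{\rm(c)} $\infspec h_t\to\infspec h$.
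\end{thm}

\begin{rem}
For $\alpha=0$ the energy asymptotics in \eqref{eq:law} is the law of Klaus and Simon. For $\alpha>0$ the field moves the threshold and changes the resonance, but the exponent stays equal to two. Once the scattering length is given, the low-energy behaviour depends on $\alpha$, $\Lambda$ and $V$ only through $\meff$ and the dressing $\Phi$.
\end{rem}

\begin{rem}
Take $n=2$, $\lambda_1=\lambda_2=\lc$ and $|y_1-y_2|=1$. Then $\infspec h=-D\kappa^2$, where $\kappa=e^{-\kappa}=0.5671\ldots$\,. Hence two critical wells at distance $R$, neither of which binds, together have binding energy $(\kappa^2+o(1))/(2\meff R^2)$. This is the inverse square attraction behind the Efimov effect. Without the field it was proved in \cite{KS79}.
\end{rem}

\begin{rem}
The error terms are not quantified, and we claim no uniformity in $\alpha$ or $\Lambda$. The mass \eqref{eq:D} governs slow free motion, by Lemma~\ref{lem:KV}. We neither need nor prove that it is also given by the curvature of $\infspec K(P)$ at $P=0$; for recent work on that curvature see \cite{Fu}. The proof relies on positivity and does not cover particles with spin.
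\end{rem}

\section{PROOF OF THEOREM 1}

\noindent We first show that $K(P)$ grows quadratically near $P=0$ and identify its scaling limit. This gives an expansion of the Birman--Schwinger operator, though only in the strong topology. The main step, Lemma~\ref{lem:compact}, supplies the compactness needed to use that expansion.

Constants $C,c>0$ may depend on $\alpha$, $\Lambda$ and $V$. The form domain of $H_0$ is $\Q=\Dom(|p|)\cap\Dom(\Hf^{1/2})$. For a bounded real potential $\mathcal V$ we write
\[
L=H_0+\mathcal V-\infspec(H_0+\mathcal V)\ge0 .
\]
For a real bounded Lipschitz function $f(x)$ and $\Psi\in\Q$ we have the localization formula
\begin{equation}\label{eq:IMS}
\langle f\Psi,Lf\Psi\rangle=\Rea\langle f^2\Psi,L\Psi\rangle+\big\||\nabla f|\Psi\big\|^2 ,
\end{equation}
understood in the sense of forms. For a bounded vector field $b(x)$ we denote the form of $b\cdot\Pi+\Pi\cdot b$ by
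\[
J_b(\Theta,\Psi)=\langle\Theta,b\cdot\Pi\Psi\rangle+\langle\Pi\Theta,b\Psi\rangle .
\]

\begin{lem}\label{lem:current}
If $\Psi\in\Q$, then $|\Psi|\in\Q$ and $\langle|\Psi|,L|\Psi|\rangle\le\langle\Psi,L\Psi\rangle$. For real $b$,
\begin{equation}\label{eq:current}
|J_b(\Psi,\Psi)|\le2\,\|b\Psi\|\,\|L^{1/2}\Psi\| .
\end{equation}
Moreover, there is $c>0$ such that
\begin{equation}\label{eq:coercive}
K(P)\ge c\min\{|P|^2,1\}\qquad\text{for all }P\in\R^3 .
\end{equation}
\end{lem}

\begin{proof}
We follow the usual proof of the diamagnetic inequality and keep the terms that it discards. Let $\ba\Psi$ be the function $k\mapsto a(k)\Psi$, so that $\|\Hf^{1/2}\Psi\|=\|\omega^{1/2}\ba\Psi\|$. In the electric representation $\ba$ is the Gaussian gradient. It maps real functions to real vectors and obeys the chain rule \cite[Chapter 1]{Nu}.

We have $A_l(x)=a(ig_l)+a^*(ig_l)$, where $g_l=g_l(x)$ is real and $\|\omega^{-1/2}g_l\|$ is finite and independent of $x$. Hence
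\[
i\Pi_l=\partial_l+\sqrt\alpha\,\big(2a(g_l)-\varphi(g_l)\big)
\]
is a real differential operator of first order. Put $s=\overline\Psi/|\Psi|$ where $\Psi\ne0$, and $s=1$ elsewhere. By the chain rule, $|\Psi|\in\Q$ and
\[
s\,i\Pi\Psi=i\Pi|\Psi|+ij,\qquad s\,\ba\Psi=\ba|\Psi|+i\jf ,
\]
with real $j$ and $\jf$. Therefore
\begin{equation}\label{eq:split}
\langle\Psi,L\Psi\rangle=\langle|\Psi|,L|\Psi|\rangle+\|j\|^2+\|\omega^{1/2}\jf\|^2 .
\end{equation}
Since $L\ge0$, both $\|j\|$ and $\|\omega^{1/2}\jf\|$ are at most $\|L^{1/2}\Psi\|$. As $J_b(\Psi,\Psi)=2\langle b|\Psi|,j\rangle$, we obtain \eqref{eq:current}.

Now let $L=H_0-E_0$, $\|\Psi\|=1$ and $\delta=\langle\Psi,L\Psi\rangle$. With integrals taken over $x$ and the Gaussian measure,
\begin{gather*}
\langle\Psi,\Pi_l\Psi\rangle=\int|\Psi|\,j_l,\qquad
\langle\Psi,A_l\Psi\rangle=2\int|\Psi|\,\langle g_l,\jf\rangle,\\
\langle\Psi,P_{{\rm f},l}\Psi\rangle=2\Rea\int\langle\ba|\Psi|,ik_l\jf\rangle .
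\end{gather*}
The last identity holds because $\langle h,k_lh\rangle=0$ for real $h$. Its right-hand side is at most $2\|\Hf^{1/2}\Psi\|\sqrt\delta$ in modulus, and $\|\Hf^{1/2}\Psi\|^2\le E_0+\delta$. The total momentum $p+\Pf=\Pi-\sqrt\alpha A+\Pf$ thus satisfies
\[
|\langle\Psi,(p+\Pf)\Psi\rangle|^2\le C\delta(1+\delta).
\]
Choose $U\Psi=\phi\otimes f$ with $\|f\|=1$, and let $|\hat\phi|^2$ concentrate at $P$. The left-hand side tends to $|P|^2$, and $\delta$ tends to $\langle f,K(P)f\rangle$. This proves \eqref{eq:coercive}.
\end{proof}

We shall use the following observation twice.

\begin{itemize}
\item[($*$)] Let $T_t$ be self-adjoint and uniformly bounded below. Let $T$ be self-adjoint and bounded below on the range of an orthogonal projection $\mathsf P$. If $(T_t+z)^{-1}\to(T+z)^{-1}\mathsf P$ weakly for all large $z$, then $F(T_t)\to F(T)\mathsf P$ strongly for every continuous $F$ vanishing at infinity.
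\end{itemize}
Indeed, weak convergence extends to all such $F$ by the Stone--Weierstrass theorem. Applied to $|F|^2$, it gives convergence of the norms.

The next lemma is a version of the Kipnis--Varadhan theorem \cite{KV}, which Betz and Spohn \cite{BeSp} applied to a particle coupled to a scalar field. We set $K_t(Q)=t^{-2}K(tQ)$.

\begin{lem}\label{lem:KV}
The number $D$ is well defined, and $0<D\le1$. For every $Q\in\R^3$ and every continuous $F$ vanishing at infinity,
\[
F(K_t(Q))\longrightarrow F(D|Q|^2)\,|\Phi\rangle\langle\Phi|\qquad\text{strongly as }t\downarrow0 .
\]
\end{lem}

\begin{proof}
Since $K(sQ)\ge0$ for all real $s$, \eqref{eq:fiber} gives
\[
|\langle f,Q\cdot vf\rangle|\le|Q|\,\|f\|\,\|K(0)^{1/2}f\|
\]
on the form domain of $K(0)$. Inserting $f=\Phi+sg$ and letting $s\to0$, we find $|\langle g,Q\cdot v\Phi\rangle|\le\frac12|Q|\,\|K(0)^{1/2}g\|$. Hence $Q\cdot v\Phi=K(0)^{1/2}\eta$ with $\eta\perp\Phi$ and $\|\eta\|\le|Q|/2$. The eigenvalue in (F2) is simple, so $\|\eta\|^2$ is a rotation invariant quadratic form in $Q$. It follows that $|Q|^2-4\|\eta\|^2=D|Q|^2$ and $0\le D\le1$.

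Fix $z>0$ and $f\in\F$, and let $f_t=(K_t(Q)+z)^{-1}f$. From $K(2P)\ge0$ and \eqref{eq:fiber} we get $K(0)\le2K(P)+2|P|^2$. Thus $f_t$ and $t^{-1}K(0)^{1/2}f_t$ are bounded. Along a subsequence they converge weakly, the first to a multiple $\mu\Phi$ of $\Phi$ and the second to a vector $Y\perp\Phi$. The equation for $f_t$ is
\[
\big(t^{-2}K(0)-2t^{-1}Q\cdot v+|Q|^2+z\big)f_t=f .
\]
Pairing it with $tg$, for $g$ in the form domain, gives in the limit $\langle K(0)^{1/2}g,Y\rangle=2\mu\langle g,Q\cdot v\Phi\rangle$. So $Y=2\mu\eta$. Pairing it with $\Phi$ gives
\[
\langle\Phi,f\rangle=-2\langle\eta,Y\rangle+(|Q|^2+z)\mu=(D|Q|^2+z)\mu .
\]
This identifies the weak limit of the resolvent, and ($*$) applies. Finally, $K_t(Q)\ge c|Q|^2$ for small $t$ by \eqref{eq:coercive}, so $D\ge c$.
\end{proof}

For $z>0$ we define the Birman--Schwinger operator and a rescaled factor of its derivative,
\[
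B(z)=w(K+z)^{-1}w,\qquad C_t(z)=t^{1/2}\,w(K+t^2z)^{-1}S_t^* .
\]
We abbreviate $w\otimes\Phi$ by $w\Phi$ and put $\gamma=(4\pi D^{3/2})^{-1}$.

\begin{lem}\label{lem:BS}
The limit $B(0)=\lim_{z\downarrow0}B(z)$ exists in norm, and for all $t,z>0$
\begin{equation}\label{eq:Cbound}
\|C_t(z)\|^2\le Cz^{-1/2},\qquad\|B(0)-B(z)\|\le C\sqrt z .
\end{equation}
As $t\downarrow0$, the operators $C_t(z)$ and their adjoints converge strongly to $|w\Phi\rangle\langle G_z\otimes\Phi|$ and its adjoint, and
\begin{equation}\label{eq:expansion}
t^{-1}\big(B(0)-B(t^2z)\big)\longrightarrow\gamma\sqrt z\;|w\Phi\rangle\langle w\Phi|\qquad\text{strongly.}
\end{equation}
\end{lem}

\begin{proof}
Define $R_P:\Hh\to\F$ by $R_P\zeta=\widehat{w\zeta}(P)$. Since $w\in L^2$, the family $R_P$ is bounded and norm continuous. Also $\int\|R_P\zeta\|^2dP\le\|w\|_\infty^2\|\zeta\|^2$, and $\langle\Phi,R_0\zeta\rangle=(2\pi)^{-3/2}\langle w\Phi,\zeta\rangle$. The Fourier transform of $C_t(z)^*\zeta$ is
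\begin{equation}\label{eq:Cstar}
Q\longmapsto(K_t(Q)+z)^{-1}R_{tQ}\,\zeta .
\end{equation}
By \eqref{eq:coercive}, the region $|Q|>1/t$ contributes an operator of squared norm at most $Ct(c+t^2z)^{-2}$. For $|Q|\le1/t$ the operator in \eqref{eq:Cstar} has norm at most $C/(c|Q|^2+z)$, which is square integrable. This proves the first bound in \eqref{eq:Cbound}. By Lemma~\ref{lem:KV}, that operator and its adjoint converge strongly for each $Q$. Dominated convergence now gives the limits of $C_t(z)^*$ and $C_t(z)$, because $\widehat G_z=(2\pi)^{-3/2}(D|Q|^2+z)^{-1}$.

The other claims follow by integrating $\frac d{dz}B(t^2z)=-t\,C_t(z)C_t(z)^*$ and using $\|G_z\|^2=\gamma/(2\sqrt z)$.
\end{proof}

By monotone convergence, $B(0)$ is the operator of the form $\int\|K(P)^{-1/2}R_P\zeta\|^2dP$. For $z>0$, the inequality $K-\lambda W\ge-z$ is equivalent to $\lambda\|B(z)\|\le1$. Hence
\begin{equation}\label{eq:BSP}
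\lc=\|B(0)\|^{-1}\in(0,\infty),\qquad\lambda\,\|B(e(\lambda))\|=1\quad\text{for }\lambda>\lc .
\end{equation}
The convex function $e$ is an increasing bijection from $[\lc,\infty)$ onto $[0,\infty)$.

We come to the compactness statement. It is formulated for several wells, as needed in Section 3. Deriving compactness from the pull-through formula is the method of \cite{GLL}. What is different here is the normalization, under which $\|\psi\|$ is not bounded.

\begin{lem}\label{lem:compact}
Fix $n$ and $\lambda_*$. Let $\psi$ range over all ground states of all operators $H_0+\sum_{i=1}^n\lambda_iV(\cdot-x_i)$ with $0\le\lambda_i\le\lambda_*$, $x_1=0$ and $x_2,\dots,x_n\in\R^3$, normalized by $\sum_i\|w(\cdot-x_i)\psi\|^2=1$. Then the vectors $w\psi$ form a relatively compact subset of $\Hh$.
\end{lem}

\begin{proof}
Let $L$ correspond to $\mathcal V=\sum_i\lambda_iV(\cdot-x_i)$, so that $L\psi=0$. All constants below are uniform in $\psi$. We write $\one_R$ for the indicator function of $\{|x|\le R\}$ and $\rho_\nu(x)=e^{-\sqrt\nu|x|/2}$ for $0<\nu\le\Lambda$.

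\vskip4pt\emph{Step 1: the size of $\psi$.} We have $(K+e)U\psi=-\mathcal VU\psi$ with some $e\ge0$. The right-hand side is bounded in $L^1(\R^3;\F)$ and in $L^2(\R^3;\F)$. By \eqref{eq:coercive}, the Fourier transform of $U\psi$ is therefore at most $C|P|^{-2}$ in norm for $|P|\le1$, and it is bounded in $L^2(|P|>1)$. Splitting it at $|P|=\vartheta\le1$, we obtain
\[
\psi=\psi'+\psi'',\qquad\sup_x\|\psi'(x)\|\le C\vartheta,\qquad\|\psi''\|^2\le C/\vartheta .
\]
The choice $\vartheta=1$ and (ii) show that $\|(1-\one_R)w\psi\|\to0$ uniformly as $R\to\infty$. So it suffices to prove that the vectors $\one_R\psi$ form a relatively compact set for each $R$. The choice $\vartheta=\min\{\sqrt\nu,1\}$ gives
\begin{equation}\label{eq:size}
\|\rho_\nu\psi\|^2\le C\nu^{-1/2}.
\end{equation}
Next apply \eqref{eq:IMS} with $f=(1+|x|)\rho_\nu$. Since $L\ge\Pi^2+\Hf-C$, and $f$ and $|\nabla f|$ are bounded by $C_\nu\rho_{\nu/4}$, we get
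\begin{equation}\label{eq:local}
\|f\,\Pi\psi\|+\|\Hf^{1/2}f\psi\|+\|p\,f\psi\|\le C_\nu .
\end{equation}

\emph{Step 2: decay of the resolvent.} Let $\nu'\ge\nu$, $\rho_\nu^{-1}\zeta\in\Hh$ and $\Theta=(L+\nu')^{-1}\zeta$. Apply \eqref{eq:IMS} with $f=\min\{\rho_\nu^{-1},M\}$, which satisfies $|\nabla f|^2\le\nu f^2/4$. This gives
\[
\tfrac34\,\|(L+\nu')^{1/2}f\Theta\|^2\le\|f\Theta\|\,\|f\zeta\| .
\]
Letting $M\to\infty$, we obtain
\begin{equation}\label{eq:agmon}
\|(L+\nu')^{1/2}\rho_\nu^{-1}\Theta\|\le\frac4{3\sqrt{\nu'}}\,\|\rho_\nu^{-1}\zeta\| .
\end{equation}

\emph{Step 3: a local infrared bound.} The pull-through formula, obtained by pairing $L\psi=0$ with vectors $a^*(h)\Theta$, reads for almost every $k$
\begin{equation}\label{eq:pull}
a_\sigma(k)\psi=-\frac{\sqrt\alpha\;\one_{\{|k|\le\Lambda\}}}{\pi|k|^{1/2}}\,(L+|k|)^{-1}e^{-ik\cdot x}\,\varepsilon_\sigma(k)\cdot\Pi\psi .
\end{equation}
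Insert $\Psi=\psi+s\Theta$ in \eqref{eq:current} and let $s\to0$. Since $L\psi=0$, we find, for real $b$ and all $\Theta\in\Q$,
\begin{equation}\label{eq:sumrule}
|J_b(\Theta,\psi)|\le\|L^{1/2}\Theta\|\,\|b\psi\| .
\end{equation}
For complex $b$ this holds with a factor two. Now let $\nu=|k|\le\Lambda$ and $b=\rho_\nu e^{-ik\cdot x}\varepsilon_\sigma(k)$. By transversality, $|\operatorname{div}b|\le\sqrt\nu\,\rho_\nu$. Since $2b\cdot\Pi=b\cdot\Pi+\Pi\cdot b+i\operatorname{div}b$, \eqref{eq:sumrule} implies
\[
|\langle\Theta',b\cdot\Pi\psi\rangle|\le C\,\|(L+\nu)^{1/2}\Theta'\|\,\|\rho_\nu\psi\|\qquad(\Theta'\in\Q).
\]
Take $\Theta'=\rho_\nu^{-1}(L+\nu)^{-1}\one_R\zeta$ with $\|\zeta\|=1$. By \eqref{eq:agmon} and \eqref{eq:size}, the right-hand side is at most $C_R\,\nu^{-1/2}\nu^{-1/4}$. Taking the supremum over $\zeta$ and using \eqref{eq:pull}, we arrive at
\begin{equation}\label{eq:IR}
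\|\one_R\,a_\sigma(k)\psi\|^2\le C_R\,|k|^{-5/2}\,\one_{\{|k|\le\Lambda\}} .
\end{equation}
The right-hand side is integrable over $\R^3$.

\vskip4pt\emph{Step 4: compactness.} By \eqref{eq:pull} we may write
\[
\one_R\,a_\sigma(k)\psi=\sum_{l=1}^3 c_l(k,\sigma)\,Y_l(k),\qquad Y_l(k)=\one_R(L+|k|)^{-1}e^{-ik\cdot x}\Pi_l\psi,
\]
with fixed one-photon vectors $c_l$. Given $\epsilon>0$, choose $\delta>0$ so that $|k|<\delta$ contributes less than $\epsilon$ to the integral of \eqref{eq:IR}, summed over $\sigma$. For $|k|\ge\delta$, the dual form of \eqref{eq:agmon} is
\[
\|\rho_\delta(L+|k|)^{-1}\zeta\|\le\frac4{3\delta}\,\|\rho_\delta\zeta\| .
\]
Together with the resolvent identity and \eqref{eq:local}, this shows that $Y_l$ is Lipschitz on the shell $\delta\le|k|\le\Lambda$, uniformly in $\psi$.

Divide the shell into finitely many cells, so small that replacing $Y_l$ by a constant on each cell changes $\one_R\,\ba\psi$ by less than $\epsilon$ in squared norm. Let $\mathsf p$ be the projection onto the span of the restrictions of the $c_l$ to the cells. It has finite rank and does not depend on $\psi$. Since $1-\mathsf p$ annihilates the approximation just constructed,
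\[
\langle\one_R\psi,d\Gamma(1-\mathsf p)\one_R\psi\rangle=\|(1-\mathsf p)\,\one_R\,\ba\psi\|^2\le2\epsilon .
\]
Also $\langle\one_R\psi,N\one_R\psi\rangle\le C_R$ by \eqref{eq:IR}. Let $\mathsf P$ project onto the states with at most $C_R/\epsilon$ photons, all in the range of $\mathsf p$. Then $\mathsf P$ has finite rank in $\F$, and $\|(1-\mathsf P)\one_R\psi\|^2\le3\epsilon$. By \eqref{eq:local} and Rellich's theorem, the vectors $\mathsf P\one_R\psi$ form a relatively compact set. As $\epsilon$ was arbitrary, the lemma follows.
\end{proof}

We can now finish the proof of the theorem. For $\lambda>\lc$ there is a ground state $\Psi_\lambda$ by (F3), and by Lemma~\ref{lem:current} we may take it nonnegative. (It is unique \cite{Hi00}, but we do not use this.) Put $\xi_\lambda=wU\Psi_\lambda/\|w\Psi_\lambda\|$. The eigenvalue equation gives
\begin{equation}\label{eq:xi}
\frac{U\Psi_\lambda}{\|w\Psi_\lambda\|}=\lambda\,(K+e(\lambda))^{-1}w\xi_\lambda,\qquad\xi_\lambda=\lambda B(e(\lambda))\,\xi_\lambda .
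\end{equation}
By Lemma~\ref{lem:compact}, every sequence $\lambda\downarrow\lc$ has a subsequence along which $\xi_\lambda$ converges in norm. The limit $\xi$ is nonnegative, has norm one, vanishes where $w$ does, and satisfies $\lc B(0)\xi=\xi$. Since $\Phi$ is strictly positive,
\[
Z:=\langle w\Phi,\xi\rangle>0 .
\]
Pairing the second equation in \eqref{eq:xi} with $\xi$ gives
\[
\Big(\frac1\lc-\frac1\lambda\Big)\langle\xi,\xi_\lambda\rangle=\big\langle\big(B(0)-B(e(\lambda))\big)\xi,\xi_\lambda\big\rangle .
\]
By \eqref{eq:expansion} and \eqref{eq:BSP} we conclude that, along the subsequence,
\begin{equation}\label{eq:norm}
\|B(e(\lambda))\|=\frac1\lambda=\frac1\lc-\big(\gamma Z^2+o(1)\big)\sqrt{e(\lambda)} .
\end{equation}

Suppose that the kernel of $1-\lc B(0)$ had dimension at least two. It would then contain a unit vector $\zeta\perp w\Phi$. By \eqref{eq:expansion}, $\langle\zeta,B(z)\zeta\rangle=1/\lc-o(\sqrt z)$, which contradicts \eqref{eq:norm}. Hence
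\begin{equation}\label{eq:kernel}
\ker\big(1-\lc B(0)\big)=\mathbb C\,\xi .
\end{equation}
In particular $\xi$ does not depend on the subsequence. So $\xi_\lambda\to\xi$, and \eqref{eq:norm} holds, as $\lambda\downarrow\lc$.

\vskip4pt\emph{Proof of} (b). By \eqref{eq:coercive}, the Fourier transform of any $u\in\X$ lies in $L^1+L^2$. Thus $u\in L^\infty+L^2$ and $wu\in\Hh$. The map $u\mapsto wu$ is a bijection from the solutions of $Ku=\lambda Wu$ onto the kernel of $1-\lambda B(0)$. Its inverse sends $\zeta$ to the function with Fourier transform $\lambda K(P)^{-1}R_P\zeta$. By \eqref{eq:kernel}, the solutions at $\lc$ are the multiples of the one, $u_1$, with $wu_1=\xi$.

The Fourier transform of $t^{-1}u_1(x/t)$ is $\lc K_t(Q)^{-1}R_{tQ}\xi$. It is bounded by $C|Q|^{-2}$ for $|Q|\le1/t$, and its squared $L^2$ norm over $|Q|>1/t$ is $O(t)$. By Lemma~\ref{lem:KV} and \eqref{eq:coercive} it converges pointwise, and hence in $L^1+L^2$, to $(2\pi)^{-3/2}\lc Z\Phi/(D|Q|^2)$. This is the transform of $\lc Z\Phi/(4\pi D|x|)$. Thus (b) holds with $u=4\pi Du_1/(\lc Z)$, and \eqref{eq:ell} becomes
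\begin{equation}\label{eq:ellZ}
\frac1{\ell(\lambda)}=\frac{4\pi D\,(\lambda-\lc)}{\lc^2Z^2}.
\end{equation}

\emph{Proof of} (a). If $\Psi$ is a ground state for some $\lambda\le\lc$, then $U\Psi$ is a square integrable solution of $Ku=\lambda Wu$. For $\lambda<\lc$ there is no nonzero solution, since $\lambda\|B(0)\|<1$. For $\lambda=\lc$ the function $u$ of (b) would be square integrable. But then $\|t^{-1}u(\cdot/t)\|^2=t\|u\|^2$ would tend to zero, contrary to (b).

\vskip4pt\emph{Proof of} (c). Equations \eqref{eq:norm} and \eqref{eq:ellZ} give $\sqrt{e(\lambda)/D}=(1+o(1))/\ell(\lambda)$, which is the first claim. Put $t=\sqrt{e(\lambda)}$. By \eqref{eq:xi}, $S_tU\Psi_\lambda$ is a positive multiple of $C_t(1)^*\xi_\lambda$. By Lemma~\ref{lem:BS} this vector converges in norm to $Z\,G_1\otimes\Phi$. Normalizing and undoing the scaling gives the second claim. \hfill$\diamondsuit$

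\section{PROOF OF THEOREM 2}

\noindent We use the resolvent formula as in the theory of point interactions \cite{AGHH}. Since we have no norm convergence, the necessary uniform bound will come from \eqref{eq:norm}.

Define $\bw:\Hh\to\Hh^n$ by $(\bw\psi)_i(x)=w(x)\psi(x+y_i/t)$, and let $\bl$ be the diagonal matrix with entries $\lambda_i(t)$. Then $h_t=t^{-2}S_t(K-\bw^*\bl\bw)S_t^*$. For $z>0$ put
\[
M_t(z)=t^{-1}\big(\bl^{-1}-\bw(K+t^2z)^{-1}\bw^*\big),\qquad\bC_t(z)=t^{1/2}\,\bw(K+t^2z)^{-1}S_t^* .
\]
Translations in $x$ commute with $K$. So Lemma~\ref{lem:BS} shows that $\|\bC_t(z)\|^2\le Cz^{-1/2}$, and that the $i$-th component of $\bC_t(z)$ converges strongly, together with its adjoint, to $|w\Phi\rangle\langle G_z(\cdot-y_i)\otimes\Phi|$. Note also that
\begin{equation}\label{eq:dM}
\frac d{dz}M_t(z)=\bC_t(z)\bC_t(z)^*\ge0 .
\end{equation}

\begin{lem}\label{lem:M}
We have
\begin{equation}\label{eq:M}
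M_t(z)_{ij}=t^{-1}\big(\lc^{-1}-B(0)\big)\delta_{ij}+\Sigma_t(z)_{ij},
\end{equation}
where $\Sigma_t(z)$ is bounded and Lipschitz in $z$ on compact subsets of $(0,\infty)$, uniformly for small $t$. As $t\downarrow0$, it converges strongly to an operator $\Sigma(z)$ with $\langle\xi,\Sigma(z)_{ij}\xi\rangle=Z^2\Gamma_{ij}(z)$. Moreover, there is $z_0$ such that $M_t(z)\ge1$ for all $z\ge z_0$ and all small $t$.
\end{lem}

\begin{proof}
By \eqref{eq:ellZ}, $t^{-1}(\lambda_i(t)^{-1}-\lc^{-1})\to-Z^2\beta_i/(4\pi D)$. Together with Lemma~\ref{lem:BS}, this proves the claims about the diagonal entries of $\Sigma_t(z)$. For $i\ne j$ we first show that
\begin{equation}\label{eq:off}
\|M_t(z)_{ij}\|\le Cz^{-1/2}\qquad(z\ge1,\ t\text{ small}).
\end{equation}
Let $L=H_0-E_0$ and $w_i=w(\cdot-y_i/t)$. For unit vectors $\zeta,\zeta'$ put
\[
f=(L+t^2z)^{-1}w_j\zeta,\qquad g=(L+t^2z)^{-1}w_i\zeta' .
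\]
We have to show that $|\langle w_i\zeta',f\rangle|\le Ct/\sqrt z$. By \eqref{eq:Cbound}, $\|f\|^2+\|g\|^2\le C/(t\sqrt z)$.

Since $w$ has compact support, for small $t$ there are smooth functions $\chi,\tilde\chi$ with values in $[0,1]$ and gradients bounded by $Ct$, with the following properties. The function $\chi$ equals one on the support of $w_i$ and zero on that of $w_j$. The function $\tilde\chi$ vanishes on both supports and equals one near the support of $b=\nabla\chi$. Then
\[
\langle w_i\zeta',f\rangle=\langle g,(L+t^2z)\chi f\rangle-\langle\chi g,(L+t^2z)f\rangle=-iJ_b(g,f)=-iJ_b(\tilde\chi g,\tilde\chi f).
\]
By \eqref{eq:current}, the hermitian form $J_b$ lies between $-C(L+t^2)$ and $C(L+t^2)$. By \eqref{eq:IMS},
\[
\langle\tilde\chi f,(L+t^2z)\tilde\chi f\rangle=\big\||\nabla\tilde\chi|f\big\|^2\le Ct/\sqrt z ,
\]
and likewise for $g$. The Schwarz inequality now gives \eqref{eq:off}.

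Integrate \eqref{eq:dM} from $z$ to $z'\ge1$, let $t\downarrow0$, and then let $z'\to\infty$ using \eqref{eq:off}. Since
\[
\int_z^\infty\langle G_s(\cdot-y_i),G_s(\cdot-y_j)\rangle\,ds=G_z(y_i-y_j),
\]
we find that $M_t(z)_{ij}$ stays bounded and converges strongly to $-G_z(y_i-y_j)\,|w\Phi\rangle\langle w\Phi|$. The Lipschitz bound also follows from \eqref{eq:dM}.

Finally, \eqref{eq:norm} says that $\|B(t^2z)\|=\lc^{-1}-\gamma Z^2t\sqrt z+o(t)$. Hence, for fixed $z$,
\[
M_t(z)_{ii}\ge Z^2\Gamma_{ii}(z)-o(1).
\]
With \eqref{eq:off} this gives $M_t(z_0)\ge1$ for a large $z_0$ and all small $t$. By \eqref{eq:dM} the bound persists for $z\ge z_0$.
\end{proof}

\emph{Proof of} (a). By the lemma, $h_t\ge-z_0$ for small $t$, and for $z\ge z_0$
\begin{equation}\label{eq:resolvent}
(h_t+z)^{-1}=(K_t(p)+z)^{-1}+\bC_t(z)^*M_t(z)^{-1}\bC_t(z).
\end{equation}
Here $K_t(p)$ acts as $K_t(Q)$ in Fourier space. By Lemma~\ref{lem:KV}, the first term converges strongly to $(Dp^2+z)^{-1}\otimes|\Phi\rangle\langle\Phi|$.

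Take $z$ so large that $\Gamma(z)$ is invertible. Given $f\in\Hh^n$, the vectors $\zeta_t=M_t(z)^{-1}f$ are bounded. Let $\zeta$ be a weak limit point. Multiplying the equation $M_t(z)\zeta_t=f$ by $t$ and using \eqref{eq:M} and \eqref{eq:kernel}, we see that $\zeta_i=\mu_i\xi$ with numbers $\mu_i$. Next pair the $i$-th component of the same equation with $\xi$. The singular term in \eqref{eq:M} drops out, and the strong convergence of the self-adjoint operators $\Sigma_t(z)$ gives
\[
Z^2\sum_j\Gamma_{ij}(z)\mu_j=\langle\xi,f_i\rangle .
\]
Hence $M_t(z)^{-1}\to Z^{-2}\,\Gamma(z)^{-1}\otimes|\xi\rangle\langle\xi|$ weakly. Since $\bC_t(z)$ converges strongly and $\langle w\Phi,\xi\rangle=Z$, the operator \eqref{eq:resolvent} converges weakly to \eqref{eq:krein} tensored with $|\Phi\rangle\langle\Phi|$. Now ($*$) gives (a).

\vskip4pt\emph{Proof of} (b). By density we may take $\phi=F(h)\phi'$ with $F$ continuous and compactly supported. By (a), $\phi\otimes\Phi$ may then be replaced by $F(h_t)(\phi'\otimes\Phi)$. Apply (a) to the functions $s\mapsto e^{-i\tau s}F(s)$. For bounded $\tau$ they form a relatively compact set in the supremum norm, so the convergence is uniform.

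\vskip4pt\emph{Proof of} (c). Put $z_t=-\infspec h_t\le z_0$. Part (a) implies $\liminf z_t\ge-\infspec h\ge0$. It remains to show that, if $z_t\to z_*>0$ along a sequence, then $-z_*$ is an eigenvalue of $h$.

By (F3) the operator with $n$ wells has a ground state $\psi_t$, which we normalize by $\|\bw U\psi_t\|=1$. The vector $\zeta_t=\bl\bw U\psi_t$ satisfies $M_t(z_t)\zeta_t=0$. Apply Lemma~\ref{lem:compact} to each component, after translating particle and field so that the corresponding well is at the origin. Along a subsequence, $\zeta_t$ converges in norm to some $\zeta\ne0$. As in the proof of (a), we find $\zeta_i=\mu_i\xi$ and $\Gamma(z_*)\mu=0$. Thus $\det\Gamma(z_*)=0$, and the proof is complete. \hfill$\diamondsuit$

\end{document}
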